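\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cory}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{eg}{Example}

\newcommand\bbz{\mathbb Z}
\newcommand\bbq{\mathbb Q}
\newcommand\bbf{\mathbb F}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\si{\sigma}
\newcommand\bla{{\boldsymbol\lambda}}
\newcommand\bmu{{\boldsymbol\mu}}
\newcommand\cala{\mathcal A}
\newcommand\calb{\mathcal B}
\newcommand\cald{\mathcal D}
\newcommand\calf{\mathcal F}
\newcommand\calt{\mathcal T}
\newcommand\calu{\mathcal U}
\newcommand\calv{\mathcal V}
\newcommand\calx{\mathcal X}
\newcommand\sss{\mathfrak S}
\newcommand\sH{\check H}
\newcommand\fl{^\flat}
\newcommand\ls{\leqslant}
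\newcommand\gs{\geqslant}
\DeclareMathOperator\Hom{Hom}
\renewcommand\labelenumi{(\theenumi)}

\begin{document}

\title{Comparing decomposition numbers in types $A^{(1)}$ and $A^{(2)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We express spin decomposition numbers of symmetric groups in odd characteristic $p$ in terms of decomposition numbers of Specht modules. In this way we obtain the whole decomposition matrix of every spin block of bar-weight $w$ whose bar-core has at least $w$ parts congruent to $\pm i$, for each $i\not\equiv0\pmod p$. There is no restriction on the defect group, and RoCK blocks are a special case. For these blocks we prove the analogue of Ariki's theorem in characteristic zero, and we show that the error in the Leclerc--Thibon conjecture is a submatrix of James's adjustment matrix. These results come from an embedding of module categories, which exists for every spin block.
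\end{abstract}

\tableofcontents

\section{Introduction}

The symmetric groups and their double covers give rise to two decomposition number problems in odd characteristic $p$: the \emph{linear} problem, for Specht modules, and the \emph{spin} problem. Neither is solved, but much more is known about the first. The theorem of Ariki \cite{ari}, conjectured by Lascoux, Leclerc and Thibon \cite{llt}, factorises the linear decomposition matrix as a matrix of canonical basis coefficients in type $A^{(1)}_{p-1}$ times an \emph{adjustment matrix}, and James's conjecture concerns the triviality of the second factor. Leclerc and Thibon \cite{lt} proposed a similar role for the canonical basis in type $A^{(2)}_{p-1}$ in the spin problem. This basis can have negative coefficients, so no analogue of Ariki's theorem holds in general.

Fayers \cite{fay} found that the two kinds of canonical basis nevertheless determine each other on a large family of weight spaces, which we call \emph{separated}. Among these are the weight spaces corresponding to the RoCK blocks of Kleshchev and Livesey \cite{kl}. For RoCK blocks with abelian defect group, Fayers, Kleshchev and Morotti \cite{fkm} proved that the canonical basis does give the decomposition numbers. Kleshchev \cite{kle} has since described RoCK blocks of arbitrary defect up to Morita equivalence, as Evseev and Kleshchev \cite{ek} had done in the linear case.

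In this paper we compare the decomposition numbers themselves. Call a strict partition $\al$ with $l$ parts \emph{typical} if no sum $\al_r+\al_s$ of positive parts is divisible by $p$, and let $\al\fl=\al-(l,l-1,\dots,1)$. We show that the row of the spin decomposition matrix labelled by $\al$ is the row of the linear decomposition matrix labelled by $\al\fl$ (Theorem~\ref{typrows}). We then give a formula for all the rows which are separated in Fayers's sense (Theorem~\ref{seprows}). This yields the entire decomposition matrix of any separated block, whatever its defect group, in terms of the decomposition matrix of one block of a symmetric group. We also prove that in characteristic zero the simple modules in separated blocks of quiver Hecke superalgebras are dual to the canonical basis (Theorem~\ref{ariki}). So in separated blocks the Leclerc--Thibon conjecture is equivalent to a case of James's conjecture (Corollary~\ref{adjust}). In a block which is not separated we obtain only some of the rows, and the general spin problem remains open.

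All of this follows from Theorem~\ref{main}, which embeds a Serre subcategory of a linear block in a spin block. For RoCK blocks we construct the embedding by finding a common quotient of the algebras in \cite{ek} and \cite{kle}, and we compute its effect on characters using Fayers's formula. We then carry it to all other blocks along the derived equivalences of Chuang and Rouquier \cite{cr}, using their observation \cite{crp} that a perverse equivalence is determined by its filtration and perversity. The main difficulty is to show that the image of the embedding is stable under induction and restriction. We overcome this by recognising the modules in the image from their gradings modulo $4$.

Two earlier results are similar in spirit. The map $\al\mapsto\al\fl$ is suggested by the typical representations of the queer Lie superalgebra in characteristic zero, where Frisk and Mazorchuk \cite{fm} proved an equivalence with blocks for $\mathfrak{gl}_l$. In the linear case, Chuang and Miyachi \cite{cm} lifted a comparison of canonical bases due to James and Mathas \cite{jm} to Morita equivalences.

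\section{Background}

Throughout we fix an odd integer $h=2n+1\gs3$ and an algebraically closed field $\bbf$ whose characteristic is either $0$ or $h$.

\subsection{Partitions}

We use the standard terminology for partitions, as in \cite[\S2]{fay}. If $\la$ is a partition with at most $l$ parts, its \emph{$l$-display} has a bead in position $\la_r+l+1-r$ for each $r\gs1$. So all the non-positive positions are occupied, and there are $l$ \emph{positive beads}. \emph{Runner $x$} is the set of positions $x+h\bbz$. Adding a node of residue $x-l$ moves a bead one step from runner $x$ to runner $x+1$.

\subsection{$h$-strict partitions}

A partition is \emph{$h$-strict} if its repeated parts are all divisible by $h$. The bar-residue of a node in column $c$ is the smaller of the residues of $c-1$ and $-c$ modulo $h$. When discussing $h$-strict partitions we say ``$i$-node'', ``addable'' and ``removable'' for the corresponding bar notions.

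For an $h$-strict partition $\al$ and $1\ls i\ls n$, let $a_i$ be the number of parts congruent to $i$ modulo $h$ minus the number congruent to $-i$. The vector $a=(a_1,\dots,a_n)$ depends only on the $h$-bar-core $\ga$ of $\al$, and this gives a bijection between bar-cores and $\bbz^n$. The length of $\ga$ is $l=\sum_i|a_i|$. We refer to the pair $(\ga,w)$, where $w$ is the bar-weight, as the \emph{block} of $\al$. The block is \emph{separated} if $|a_i|\gs w$ for every $i$.

Say that $\al$ is \emph{typical} if $h\nmid\al_r+\al_s$ for all $1\ls r\ls s\ls l(\al)$; equivalently, if $l(\al)=l$. Let $\calt(\ga,w)$ be the set of typical partitions in the block $(\ga,w)$. For $\al\in\calt(\ga,w)$ define
\[
\al\fl=(\al_1-l,\ \al_2-l+1,\ \dots,\ \al_l-1).
\]
The positive beads in the $l$-display of $\al\fl$ are then the parts of $\al$.

\begin{lemma}\label{bij}
The map $\al\mapsto\al\fl$ is a bijection from $\calt(\ga,w)$ to the set of partitions with $h$-core $\ga\fl$, $h$-weight $w$ and at most $l$ parts. These partitions are all $h$-regular. Their number equals the number of $n$-tuples of partitions of total size $w$ if and only if $(\ga,w)$ is separated.
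\end{lemma}

\begin{proof}
Both sets are obtained by sliding the positive beads of $\ga\fl$ a total of $w$ steps along their runners. So both are indexed by the $n$-tuples of partitions of total size $w$ in which the $i$th has at most $|a_i|$ parts. There is no positive bead on runner $0$, so there are never $h$ consecutive positive beads.
\end{proof}

\subsection{The Fock spaces}

Let $\calf$ be the level $1$ Fock space for $U_{q^2}(A^{(1)}_{h-1})$, and $\check\calf$ the level $1$ Fock space for $U_q(A^{(2)}_{h-1})$, with the conventions of \cite[\S2]{fay}. Their standard bases consist of partitions and $h$-strict partitions respectively, and we write $(v,\xi)$ for the coefficient of $\xi$ in $v$. In both cases we write $e_i,f_i$ for the generators, which remove and add $i$-nodes. The following facts can be read from the formulae for these actions \cite{llt,lt,fay}.
\begin{itemize}
\item[(F1)]
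Suppose $\xi$ has no removable $i$-nodes and (in the case of $\check\calf$) no positive part divisible by $h$. Let $\xi^+$ be obtained by adding all the addable $i$-nodes, say $k$ of them. Then $\xi^+$ has no addable $i$-nodes, $f_i^{(k)}\xi=\xi^+$ and $e_i^{(k)}\xi^+=\xi$.
\item[(F2)]
If $0<i<n$, the coefficients in the actions of $e_i$ and $f_i$ on $\check\calf$ are computed from the left-to-right sequence of addable and removable $i$-nodes by the same rule as in $\calf$.
\item[(F3)]
If $\al$ is strict, then at $q=1$ the coefficient $(f_{i_N}\dots f_{i_1}\varnothing,\al)$ in $\check\calf$ is $2^{b(\al)}$ times the number of standard shifted $\al$-tableaux with bar-residue sequence $i_1\dots i_N$. Here $b(\al)=\sum\lfloor(\al_r-1)/h\rfloor$, summing over the positive parts.
\end{itemize}
Let $\calv$ and $\check\calv$ be the submodules generated by $\varnothing$. Their weight spaces are indexed by blocks, and the dimension of $\check\calv(\ga,w)$ is the number of $n$-tuples of partitions of total size $w$. Each has a bar-invariant \emph{canonical basis} and a symmetric bilinear \emph{Shapovalov form} $\langle\,,\rangle$, with $\langle G,G'\rangle\in\delta_{GG'}+q\bbz[q]$ for canonical basis vectors $G,G'$ \cite{kas}. A \emph{monomial} is a vector $f_{i_s}^{(r_s)}\dots f_{i_1}^{(r_1)}\varnothing$.

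\subsection{Quiver Hecke algebras}\label{klrsec}

For an $h$-core $\nu$, let $H(\nu,w)$ be the corresponding level $1$ cyclotomic quiver Hecke algebra of type $A^{(1)}_{h-1}$ over $\bbf$, \emph{with all degrees doubled}. By \cite{bkiso}, it is a block of a symmetric group if $\bbf$ has characteristic $h$, and a block of a Hecke algebra at a primitive $h$th root of unity otherwise. Let $\sH(\ga,w)$ be the level $1$ cyclotomic quiver Hecke superalgebra of type $A^{(2)}_{h-1}$ \cite{kkt,kl}. We forget its parity and regard it as a $\bbz$-graded algebra. Modules are finite-dimensional and graded, and functors are $\bbf$-linear and commute with grading shifts. We write $[M]$ for the class of $M$ in the Grothendieck group, with scalars extended to $\bbq(q)$.

We use the categorification theorems of \cite{bkdec} and \cite{kko} in the following form, which applies to both families of algebras.
\begin{itemize}
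\item
The Grothendieck group of a block is the dual of the corresponding weight space of $\calv$ or $\check\calv$, via $[M](f_{i_N}\dots f_{i_1}\varnothing)=\dim_qe(i_1\dots i_N)M$.
\item
There are exact functors $E_i^{(r)}$ and $F_i^{(r)}$ which act as the transposes of $f_i^{(r)}$ and $e_i^{(r)}$, and $F_i^{(r)}$ is left adjoint to a shift of $E_i^{(r)}$.
\item
For each monomial $g$ there is a projective module $P_g$ with $\dim_q\Hom(P_g,M)=[M](g)$ and $\dim_q\Hom(P_g,P_{g'})=\langle g,g'\rangle$.
\end{itemize}
A standard basis vector $\xi$ defines an element $[\xi]$ of the Grothendieck group, namely $v\mapsto(v,\xi)$. If $\calx$ is a set of standard basis vectors in a block, let $\langle\calx\rangle$ be the category of modules whose classes lie in the span of the $[\xi]$ for $\xi\in\calx$.

In the linear case $[\la]$ is the class of a graded lift of the Specht module $S^\la$ \cite{bkw}. Up to shift, the simple modules are James's modules $D^\mu$ for $\mu$ $h$-regular. We have $[S^\mu:D^\mu]=1$, and $[S^\la:D^\mu]=0$ unless $\mu\trianglerighteq\la$.

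\section{Comparison functors}

In this section we state our main theorem and prove two preparatory lemmas. Given a block $(\ga,w)$, let
\[
\cald(\ga,w)=\langle\{\al\fl\mid\al\in\calt(\ga,w)\}\rangle.
\]
By Lemma~\ref{bij} and unitriangularity, this is the Serre subcategory of $H(\ga\fl,w)$-modules generated by the shifts of the modules $D^{\al\fl}$, and the classes $[\al\fl]$ form a basis of its Grothendieck group. So there is a linear map $\phi$ from this group to the Grothendieck group of $\sH(\ga,w)$ given by
\[
\phi[\al\fl]=[\al].
\]

For a residue sequence $\mathbf i$ in type $A^{(1)}_{h-1}$, let $t(\mathbf i)$ be twice the number of pairs $r<s$ with $i_s=i_r+1$. Call an $H(\nu,w)$-module $M$ \emph{pure} if there is $c$ such that each $e(\mathbf i)M$ is concentrated in degrees congruent to $t(\mathbf i)+c$ modulo $4$.

\begin{lemma}\label{pure}
Every $H(\nu,w)$-module is a direct sum of pure modules. The functors $E_i^{(r)}$ and $F_i^{(r)}$ take pure modules to pure modules.
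\end{lemma}

\begin{proof}
A crossing of two adjacent residues has degree $2$ and changes $t(\mathbf i)$ by $\pm2$. The other generators have degree divisible by $4$ and do not change $t(\mathbf i)$. So $\deg-t(\mathbf i)$ splits any module into four pure summands. The difference $t(\mathbf ii)-t(\mathbf i)$ depends only on $i$ and the block, so $E_i$ preserves purity. For the same reason the image of a pure module $M$ in $F_iM$ lies in one summand, and this image generates $F_iM$. Divided powers are shifted summands of powers.
\end{proof}

A \emph{comparison functor} for $(\ga,w)$ is an exact, fully faithful functor $\Phi$ from $\cald(\ga,w)$ to the category of $\sH(\ga,w)$-modules with the following properties. (``Image'' always means essential image.)
\begin{itemize}
\item[(C1)]
$[\Phi M]=\phi[M]$ for every $M$.
\item[(C2)]
The image of $\Phi$ is closed under submodules and quotients.
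\item[(C3)]
If $N$ is an $\sH(\ga,w)$-module and $[N]=\phi[M]$ for some pure $M\in\cald(\ga,w)$, then $N$ lies in the image of $\Phi$.
\end{itemize}

\begin{thm}\label{main}
Every block $(\ga,w)$ has a comparison functor.
\end{thm}

We prove this in the next two sections. By (C2), a comparison functor sends non-isomorphic simple modules to non-isomorphic simple modules, so its existence implies that $\phi$ is injective. By Lemma~\ref{bij}, every simple $\sH(\ga,w)$-module arises in this way if and only if $(\ga,w)$ is separated.

We will often use the following version of the Scopes equivalence, which holds for both families of algebras.

\begin{lemma}\label{scopes}
Suppose $\calx$ is a set of partitions in one block, each satisfying the hypothesis of \textup{(F1)}, and let $\calx^+=\{\xi^+\mid\xi\in\calx\}$. Then $F_i^{(k)}$ is an equivalence from the category of modules in this block killed by $E_i$ to the category of modules in the block of $\calx^+$ killed by $F_i$, with inverse $E_i^{(k)}$. It sends $[\xi]$ to $[\xi^+]$, and restricts to an equivalence $\langle\calx\rangle\to\langle\calx^+\rangle$.
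\end{lemma}

\begin{proof}
The integer $k$ is the $\mathfrak{sl}_2$-weight of the block. So the two functors induce mutually inverse maps between the Grothendieck groups of the two categories. Being exact, they therefore send simple modules to simple modules. The unit and counit of the adjunction are non-zero on simple modules, hence are isomorphisms on simple modules, and hence on all modules by induction on length. By (F1) we have $E_i[\xi]=0=F_i[\xi^+]$ and $F_i^{(k)}[\xi]=[\xi^+]$, which gives the rest.
\end{proof}

\section{Comparing RoCK blocks}\label{rocksec}

In this section we fix $w\gs1$ and assume that $a_1$ and all the differences $a_{i+1}-a_i$ are positive and sufficiently large in terms of $h$ and $w$. Then $(\ga,w)$ is a RoCK block. A partition in $\calt(\ga,w)$ is determined by its \emph{quotient} $\si=(\si(1),\dots,\si(n))$, where $\si(i)$ records the displacements of the beads on runner $i$. Our aim is the following.

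\begin{propn}\label{base}
Under these assumptions, $(\ga,w)$ has a comparison functor.
\end{propn}

\subsection{The linear block}

The block $(\ga\fl,w)$ is not RoCK, so we begin by replacing it. In the $l$-display of $\ga\fl$, call runners $1,\dots,n$ \emph{high} and the others \emph{low}. The partitions $\al\fl$ are those obtained by moving beads on the high runners only.

Translate the low runners by multiples of $h$ with sum zero, so that their first empty positions increase by at least $wh$ at each step from runner $n+1$ to runner $h$. This permutation of $\bbz$ is a product of a bounded number of simple affine transpositions, each interchanging two adjacent runners. At each step either both runners are low, and so have no displaced beads, or their first empty positions in the core are more than $2wh$ apart. In either case the relevant nodes are all addable, or all removable, throughout our family of partitions.

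The resulting core $\nu$ is $w$-Rouquier. Relabel its runners $-n,\dots,n$ in increasing order of first empty position, so that the high runners keep their labels. Lemmas~\ref{scopes} and~\ref{pure} give an equivalence, preserving purity and classes of Specht modules, from $\cald(\ga,w)$ to a Serre subcategory $\cald$ of $H(\nu,w)$-modules. The Grothendieck group of $\cald$ is spanned by the classes of the partitions with quotient $(\varnothing,\dots,\varnothing,\si(1),\dots,\si(n))$. We may work with $\cald$ from now on. In both Fock spaces, we write $\si$ for the partition with quotient $\si$.

We need the following special case of the formulae for the canonical bases.

\begin{thm}[{\cite{ct,lm}, \cite[Theorems 8.1 and 8.2]{fay}}]\label{rockcb}
Let $G$ run over the canonical basis of either $\calv(\nu,w)$ or $\check\calv(\ga,w)$. The non-zero vectors $((G,\si))_\si$ are indexed by the tuples of partitions $\kappa=(\kappa(0),\dots,\kappa(n-1))$ of total size $w$, and in both cases the entries are
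\[
c_{\si\kappa}(q)=q^{2(\sum_ii|\si(i)|-\sum_jj|\kappa(j)|)}\sum_{\rho,\tau}\ \prod_{i=1}^nc^{\si(i)}_{\rho(i)\tau(i)}\,c^{\kappa(i-1)}_{\rho(i-1)\tau(i)'}.
\]
Here the $c^*_{**}$ are Littlewood--Richardson coefficients, and $\rho(0)=\rho(n)=\varnothing$.
\end{thm}

The matrix $(c_{\si\kappa}(1))$ is invertible: among the $\si$ with $c_{\si\kappa}\neq0$, the sum $\sum_ii|\si(i)|$ is maximised only when $\si(i)=\kappa(i-1)'$ for all $i$.

\subsection{Generalised Schur algebras}

Let $B$ be the zigzag algebra with vertices $-n,\dots,n-1$. It has an arrow in each direction between consecutive vertices. Paths of length $3$ and non-cyclic paths of length $2$ are zero, and all cycles of length $2$ at the vertex $j$ equal a single element $c_j$. Let $A$ be defined by the same relations on the vertices $0,\dots,n-1$, with an additional loop $u$ at $0$; so $u^2=c_0$. Both algebras have the quotient
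\[
Z=A/(u)=B/(\text{negative vertices}).
\]
All arrows, including $u$, are odd and have degree $2$.

Let $C$ be one of $A,B,Z$, defined over $\bbz$, with its basis of vertices, arrows and cycles. The group $\sss_w$ acts on the superalgebra $M_w(C)^{\otimes w}$ by signed place permutations. The invariants have a basis of signed orbit sums, indexed by multisets of $w$ elements $zE_{rs}$ in which $z$ is a basis element and no odd element is repeated. Multiply each orbit sum by the factorials of the multiplicities of the elements $c_jE_{rs}$. The resulting elements span a subring \cite{km}, and we let $T^C$ be the $\bbf$-algebra obtained by extending scalars.

Let $\bla=(\la^{(j)})$ be a family of compositions with $w$ parts, indexed by the vertices and of total size $w$. The orbit sum containing $\la^{(j)}_r$ copies of the vertex $j$ in position $(r,r)$ is an idempotent $\xi_\bla$. These idempotents are orthogonal and sum to $1$.

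We also attach a monomial to $\bla$. In the spin case, for $0\ls j<n$, let $f(j,k)$ be the operator which applies the divided powers
\[
n^{(k)},\ (n-1)^{(2k)},\dots,(j+1)^{(2k)},\ j^{(k)},\dots,1^{(k)},\ 0^{(2k)},\ 1^{(k)},\dots,j^{(k)}
\]
in this order. In the linear case, for $-n\ls j<n$, let $f(j,k)$ apply in turn the $k$th divided powers which move beads off runners $n,n-1,\dots,j+1$ and then off runners $-n,\dots,j$. Let $\check g_\bla$ and $g_\bla$ be obtained by applying all the operators $f(j,\la^{(j)}_r)$ to $\ga$ and $\nu$ respectively, in lexicographic order of $(r,j)$. These monomials correspond to the Gelfand--Graev idempotents of \cite{kle} and \cite{ek}.

\begin{thm}[{\cite[Theorems B and C]{kle}; \cite[Theorem A and its proof]{ek}}]\label{morita}
A direct sum of suitable shifts of the modules $P_{\check g_\bla}$ is a projective generator for $\sH(\ga,w)$. Its opposite endomorphism algebra is isomorphic to $T^A$ as a graded algebra, with the projections corresponding to the idempotents $\xi_\bla$. The same holds for the modules $P_{g_\bla}$, the algebra $H(\nu,w)$ and $T^B$.
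\end{thm}

In fact no shifts are needed. The graded dimension of $\xi_\bla T^C\xi_\bmu$ is symmetric in $\bla$ and $\bmu$, as is the Shapovalov form, so the shifts attached to $\bla$ and $\bmu$ agree whenever $\xi_\bla T^C\xi_\bmu\neq0$. This relation connects all the $\bla$. So we may identify $\sH(\ga,w)$-modules $N$ with $T^A$-modules, and $H(\nu,w)$-modules $M$ with $T^B$-modules, in such a way that
\begin{equation}\label{weights}
\dim_q\xi_\bla N=[N](\check g_\bla),\qquad\dim_q\xi_\bla M=[M](g_\bla).
\end{equation}

There are surjections $T^A\to T^Z$ and $T^B\to T^Z$, whose kernels are spanned by the basis elements involving some $z$ which vanishes in $Z$. For $x\in M_w(C)$ let $\partial(x)=\sum1\otimes\dots\otimes x\otimes\dots\otimes1\in T^C$. The map $\partial$ preserves supercommutators.

\begin{lemma}\label{kernels}
The kernel of $T^A\to T^Z$ is generated as an ideal by the elements $\partial(uE_{rs})$. The kernel of $T^B\to T^Z$ is generated by the idempotents $\xi_\bla$ with $\la^{(j)}\neq0$ for some $j<0$.
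\end{lemma}

\begin{proof}
Suppose a basis element $\eta$ involves $zE_{rs}$, where $z$ is $u$ or $c_0$. Choose an index $t$ which is not the row index of any of the other $w-1$ factors, and form $\eta'$ by replacing this one factor with the vertex $0$ in position $(t,s)$. Then $\partial(zE_{rt})\eta'=\pm\eta$. (When $z=c_0$, the multiplicity of $c_0E_{rs}$ appears as a coefficient, and is absorbed by the factorial in the definition of $\eta$.) In the case of $B$, any other basis element in the kernel involves a path which begins or ends at a negative vertex, and so lies in the stated ideal.

It remains to show that $\partial(c_0E_{rs})$ lies in the stated ideals. In $T^A$ the supercommutator of $\partial(uE_{rr})$ and $\partial(uE_{rs})$ is $(1+\delta_{rs})\partial(c_0E_{rs})$, and $2$ is invertible in $\bbf$. In $T^B$, write $c_0=xy$ where $x,y$ are the arrows between $0$ and $-1$. The supercommutator of $\partial(xE_{r1})$ and $\partial(yE_{1s})$ is $\partial(c_0E_{rs})+\delta_{rs}\partial(c_{-1}E_{11})$.
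\end{proof}

\subsection{Comparing the monomials}

\begin{lemma}\label{pieri}
If $\la^{(j)}\neq0$ for some $j<0$, then $(g_\bla,\si)=0$ for all $\si$. Otherwise, at $q=1$ both $(g_\bla,\si)$ and $(\check g_\bla,\si)$ equal the coefficient of $\prod_is_{\si(i)}(X_i)$ in
\[
\prod_{j,r}\ \sum_t\mathrm h_{\la^{(j)}_r-t}(X_j)\,\mathrm e_t(X_{j+1}).
\]
Here $s,\mathrm h,\mathrm e$ denote Schur, complete and elementary symmetric functions, and $X_0$ is empty.
\end{lemma}

Calculations of this kind appear in \cite{ct,ek,fkm}; we include a proof to fix the normalisation.

\begin{proof}
Consider the spin case. Adding nodes cannot shorten a partition, so we need only find $(f(j,k)\al,\be)$ when $\al$ and $\be$ are both typical with bar-core $\ga$.

Regard each added node as a bead crossing an edge $x\to x+1$. The changes on different runners take place far apart. So the edges crossed form $k$ intervals of length $h$, one starting on runner $i$ for each node of $\be(i)\setminus\al(i)$. These intervals do not overlap, because the bar-residue $n$ occurs in only one divided power. In an interval starting on runner $i$ the edges have bar-residues
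\[
i,\ i+1,\dots,n,\dots,1,\ 0,\ 0,\ 1,\dots,i-1.
\]
The interior positions before the edge of bar-residue $n$ are occupied, and those after it are empty. So this edge is crossed first, and on each side of it the edges are crossed in order of their distance from it. (The two edges of bar-residue $0$ are crossed in the same step.)

The condition on the right-hand side forces $i\ls j+1$. It also forces each of the $k$ intervals to use the first occurrence of each of $j,\dots,1$, which exhausts those divided powers. So the edges on the left-hand side with bar-residue at most $j$ must use the second occurrences. They must be crossed in decreasing order of bar-residue, while the second occurrences come in increasing order, so $i\gs j$. For $i\in\{j,j+1\}$ there is exactly one way to time the crossings.

Finally, suppose two intervals on runner $i$ meet at position $x$. If $i=j+1$, the edge leaving $x$ is crossed before the edge entering $x$, so $x$ must be occupied. If $i=j$ the order is reversed, so $x$ must be empty. These conditions say that $\be(j+1)\setminus\al(j+1)$ is a vertical strip and $\be(j)\setminus\al(j)$ is a horizontal strip. When they hold, the coefficient is a power of $q$. The result now follows from the Pieri rules.

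In the linear case the same argument applies, and is simpler because each residue occurs only once in $f(j,k)$. It shows that $f(j,k)$ adds a horizontal strip on runner $j$ and a vertical strip on runner $j+1$. If $j<0$, both these runners are low.
\end{proof}

\begin{lemma}\label{samemon}
If $\la^{(j)}=0$ for all $j<0$, then $(g_\bla,\si)=(\check g_\bla,\si)$ for all $\si$. The vectors $\check g_\bla$ span $\check\calv(\ga,w)$.
\end{lemma}

\begin{proof}
Let $g$ be $g_\bla$ or $\check g_\bla$, and write $g=\sum m_GG$ in terms of the canonical basis. Each $m_G\in\bbz[q,q^{-1}]$ is bar-invariant. If $q^{-d}$ is the lowest power of $q$ occurring in any $m_G$, then the coefficient of $q^{-2d}$ in $\langle g,g\rangle$ is a non-zero sum of squares. But $\langle g,g\rangle=\dim_q\xi_\bla T^C\xi_\bla$ is a polynomial in $q$. So $d=0$, and every $m_G$ is an integer.

By Theorem~\ref{rockcb}, it follows that $(g,\si)=\sum_\kappa m_\kappa c_{\si\kappa}(q)$ for some integers $m_\kappa$. These integers are determined by the values at $q=1$, which agree in the two cases by Lemma~\ref{pieri}.

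In the product in Lemma~\ref{pieri}, the part on which $\sum_ii|\si(i)|$ is largest is $\prod_j\mathrm e_{\la^{(j)}}(X_{j+1})$. So the rank of the matrix $((\check g_\bla,\si))$ is the number of tuples $\si$, which is $\dim\check\calv(\ga,w)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{base}]
By \eqref{weights} and Lemmas~\ref{kernels} and~\ref{pieri}, every module in $\cald$ is a $T^Z$-module. Up to shift, $\cald$ has $\dim\check\calv(\ga,w)$ simple modules, and $T^Z$ has at most this many because it is a quotient of $T^A$. So the Serre subcategory $\cald$ is the category of all $T^Z$-modules. Let $\Phi$ be inflation along $T^A\to T^Z$. This is exact and fully faithful, and satisfies (C2).

Suppose $M\in\cald$, with $[M]=\sum m_\si[\si]$. Then
\[
(\phi[M])(\check g_\bla)=\sum_\si m_\si(\check g_\bla,\si)=\sum_\si m_\si(g_\bla,\si)=\dim_q\xi_\bla M=[\Phi M](\check g_\bla)
\]
by Lemma~\ref{samemon} and \eqref{weights}. Since the $\check g_\bla$ span, (C1) holds.

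Each space $\xi_\bla M$ is a shifted summand of some $e(\mathbf i)M$. So there are integers $t(\bla)$ such that, for any pure $H(\nu,w)$-module $M$, the space $\xi_\bla M$ lies in degrees congruent to $t(\bla)+c$ modulo $4$, with $c$ depending only on $M$. If $|\la^{(j)}|=|\mu^{(j)}|$ for all $j$, then $\xi_\bla T^B\xi_\bmu$ and $\xi_\bmu T^B\xi_\bmu$ are both non-zero in degree $0$. Since $P_{g_\bmu}$ is pure, this gives $t(\bla)\equiv t(\bmu)\pmod4$.

Now suppose $[N]=\phi[M]$ with $M\in\cald$ pure. Then $\dim_q\xi_\bla N=\dim_q\xi_\bla M$ for all $\bla$. The element $\partial(uE_{rs})$ has degree $2$, and maps $\xi_\bmu N$ to a space $\xi_\bla N$ with $|\la^{(j)}|=|\mu^{(j)}|$ for all $j$. So it acts as zero. By Lemma~\ref{kernels}, $N$ is a $T^Z$-module, and (C3) holds.
\end{proof}

\section{Comparing arbitrary blocks}

\subsection{Derived equivalences}

Fix either a residue $i$ in the linear case, or a bar-residue $0<i<n$ in the spin case, and write $E=E_i$, $F=F_i$. Consider a string of blocks whose weights differ by multiples of the $i$th simple root. The functors $E$ and $F$ are biadjoint up to shift, and their powers carry actions of nil Hecke algebras. So we have an $\mathfrak{sl}_2$-categorification \cite{cr,rou}; for the spin case, where $i$ is an even vertex, see \cite{kko,be}.

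Call a full subcategory $\cala=\bigoplus_k\cala_k$ of the modules in this string \emph{stable} if it is closed under shifts, finite direct sums, submodules, quotients, $E$ and $F$. Here $k$ denotes the $\mathfrak{sl}_2$-weight. Each $\cala_k$ is then the category of modules for a graded quotient algebra, and $\cala$ is again an $\mathfrak{sl}_2$-categorification.

Fix $k\gs0$. The \emph{depth} of a simple module $L\in\cala_k$ is the largest $r$ for which $E^rL\neq0$. For $L\in\cala_{-k}$ we define depth using $F$ instead.

\begin{thm}[{\cite[Theorem 6.4]{cr}, \cite[Proposition 8.4]{crp}; see \cite{hlly} for the graded version}]\label{rickard}
There is a complex of functors $\Theta$ inducing an equivalence $D^b(\cala_k)\to D^b(\cala_{-k})$. Its term in degree $-r$ is $F^{(k+r)}E^{(r)}$, with a grading shift depending only on $k$ and $r$. There is a depth-preserving bijection $L\mapsto\tilde L$ on simple modules such that, if $L$ has depth $r$, then $\tilde L$ occurs once in $H^{-r}(\Theta L)$ and every other composition factor of $H^*(\Theta L)$ has depth less than $r$.
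\end{thm}

The next lemma is a case of the uniqueness of perverse equivalences \cite{crp}. We give the short proof.

\begin{lemma}\label{unique}
Suppose $\cala$ and $\calb$ are stable subcategories, and $\Phi:\cala_k\to\calb_k$ is an equivalence preserving the depths of simple modules. Then $\Psi=\Theta\Phi\Theta^{-1}$ restricts to an equivalence $\cala_{-k}\to\calb_{-k}$.
\end{lemma}

\begin{proof}
In each of the four derived categories, let $\calu_r$ consist of the complexes whose cohomology has only composition factors of depth at most $r$. By Theorem~\ref{rickard} and induction on $r$, the functor $\Theta$ maps $\calu_r$ onto $\calu_r$, and $\Theta L\cong\tilde L[r]$ modulo $\calu_{r-1}$ when $L$ has depth $r$. So there is a depth-preserving bijection $S\mapsto S'$ from the simple modules in $\cala_{-k}$ to those in $\calb_{-k}$, with $\Psi S\cong S'$ modulo $\calu_{r-1}$ when $S$ has depth $r$.

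We show that $\Psi S\cong S'$ by induction on $r$. If $T$ is simple of smaller depth, then $\Psi T\cong T'$, so
\[
\Hom(\Psi S,T'[j])=0=\Hom(T',\Psi S[j])\qquad\text{for }j\ls0.
\]
Hence the highest non-zero cohomology of $\Psi S$ is not in positive degree, and the lowest is not in negative degree. So $\Psi S$ is a module. It has no simple submodule or quotient of depth less than $r$, and its only other composition factor is a single copy of $S'$. So $\Psi S\cong S'$. An equivalence which matches up the simple modules matches up their iterated extensions, and the result follows.
\end{proof}

Both results also hold with $E$ and $F$ interchanged and $k\ls0$.

\subsection{Changing the bar-core}

Fix $w$, and call $a\in\bbz^n$ \emph{good} if the corresponding block $(\ga,w)$ has a comparison functor.

\begin{propn}\label{swap}
Suppose $a$ is good, $0<i<n$ and $a_i,a_{i+1}>0$. Then the vector obtained by interchanging $a_i$ and $a_{i+1}$ is good.
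\end{propn}

\begin{proof}
Consider the spin $i$-string through $(\ga,w)$ and the linear $(i-l)$-string through $(\ga\fl,w)$. In each string the given block has $\mathfrak{sl}_2$-weight $k=a_i-a_{i+1}$, and the block we want has weight $-k$. We assume $k\gs0$; otherwise we interchange $E$ and $F$ throughout.

The partitions in the linear string with at most $l$ parts all have the form $\al\fl$, where $\al$ is a typical partition in the spin string with no parts congruent to $-i$ or $-i-1$. For such $\al$, the addable and removable $i$-nodes come from beads on runners $i$ and $i+1$. They correspond, in order, to the addable and removable $(i-l)$-nodes of $\al\fl$. So the modules in the linear string whose composition factors are labelled by partitions with at most $l$ parts form a stable subcategory $\cala$. By (F2), the maps $\phi$ for the various weights together commute with $E$ and $F$.

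Let $\Phi$ be the given comparison functor on $\cala_k$. Define $\calb$ to consist of the modules $N$ in the spin string such that $XN$ lies in the image of $\Phi$, for every composite $X$ of functors $E$ and $F$ (possibly empty) ending in weight $k$. By (C2) and exactness, $\calb$ is stable. We claim that in any weight,
\begin{equation}\label{key}
\text{if $[N]=\phi[M]$ for a pure module $M\in\cala$, then $N\in\calb$.}
\end{equation}
Indeed, $[XN]=\phi[XM]$ and $XM\in\cala_k$ is pure by Lemma~\ref{pure}, so $XN$ lies in the image of $\Phi$ by (C3).

Every module in $\cala_k$ is a direct sum of pure modules, so (C1) and \eqref{key} show that $\calb_k$ is exactly the image of $\Phi$. Moreover, $[F^rE^r\Phi M]=[\Phi F^rE^rM]$, and by adjunction $F^rE^r$ kills a module if and only if $E^r$ does. So $\Phi$ preserves depth.

Now Lemma~\ref{unique} gives an equivalence $\Psi:\cala_{-k}\to\calb_{-k}$. It satisfies (C1) because $\Theta$ acts on both Grothendieck groups by the same expression in $E$ and $F$. It satisfies (C2) because $\calb$ is stable, and (C3) by \eqref{key}.
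\end{proof}

\begin{propn}\label{easy}
Suppose $a$ is good, and $a'$ is obtained from $a$ in one of the following ways:
\begin{enumerate}
\item
interchanging $a_i$ and $a_{i+1}$, where $a_ia_{i+1}\ls0$;
\item
replacing $a_n$ with $-a_n$;
\item
replacing $a_1$ with $1-a_1$, where $a_1\gs1$.
\end{enumerate}
Then $a'$ is good.
\end{propn}

\begin{proof}
Let $\ga'$ be the new bar-core and $l'$ its length. In an $l'$-display, suppose $x\not\equiv0$ and one of runners $x$ and $x+1$ has no positive beads. A \emph{free move} transfers all the positive beads from the other runner to this one. By Lemma~\ref{scopes} a free move induces an equivalence, and this preserves purity.

We define an injection $\al\mapsto\al^*$ from $\calt(\ga',w)$ to $\calt(\ga,w)$. In cases (1) and (2), taking $i=n$ in (2), either no $\al$ has a removable $i$-node or no $\al$ has an addable $i$-node. Accordingly we form $\al^*$ by adding or removing all possible $i$-nodes. Then $\al^{*\flat}$ is obtained from $\al\fl$ by at most two free moves.

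In case (3), $\al$ has no positive parts congruent to $0$ or $1$. We form $\al^*$ by adding all the addable $0$-nodes; that is, we add $2$ to each part congruent to $-1$ and append a part equal to $1$. In the $l'$-display of $\al^{*\flat}$ the positive beads are in positions $\al^*_r-1$ for $r\ls l'$. So $\al^{*\flat}$ is obtained from $\al\fl$ by the free move from runner $h-1$ to runner $h$, followed by the free moves from runner $x$ to runner $x-1$ for $x=2,\dots,h-2$ in turn.

In each case let $\calx$ be the set of partitions $\al^*$. Lemma~\ref{scopes} gives a purity-preserving equivalence $Y$ from $\cald(\ga',w)$ to the Serre subcategory $\langle\calx\fl\rangle$ of $\cald(\ga,w)$, with $[\al\fl]\mapsto[\al^{*\flat}]$. It also gives an equivalence $\check Y$ between Serre subcategories containing $\langle\calt(\ga',w)\rangle$ and $\langle\calx\rangle$, with $[\al]\mapsto[\al^*]$. So $\Phi'=\check Y^{-1}\Phi Y$ is defined, is exact and fully faithful, and satisfies (C1) and (C2).

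Suppose $[N]=\phi[M]$ with $M\in\cald(\ga',w)$ pure. Then $[\check YN]=\phi[YM]$, so $\check YN\cong\Phi M_1$ for some $M_1$, by (C3) for $\Phi$. Since $\phi$ is injective for the block $(\ga,w)$, we have $[M_1]=[YM]$. So $M_1\in\langle\calx\fl\rangle$, and $N$ lies in the image of $\Phi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $w=0$, both algebras are matrix algebras and the result is clear, so assume $w\gs1$. Suppose $a$ is good and has non-negative entries. By Propositions~\ref{swap} and~\ref{easy}(1), every permutation of $a$ is good. If $a_1\gs1$, then applying operation (3), then (1) repeatedly, then (2) shows that $(a_2,\dots,a_n,a_1-1)$ is good. So we may decrease any positive entry by $1$. Proposition~\ref{base} supplies good vectors whose entries are all arbitrarily large, and therefore every non-negative vector is good.

Given any vector, we can move its last negative entry to the end using (1) and change its sign using (2). Repeating this gives a non-negative vector. These operations are reversible, so every vector is good.
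\end{proof}

\section{Separated blocks in characteristic zero}

We now prove the analogue of Ariki's theorem. For a restricted $h$-strict partition $\be$, write $\sum_\al\check d_{\al\be}(q)\al$ for the corresponding canonical basis vector of $\check\calv$.

\begin{thm}\label{ariki}
Suppose $\bbf$ has characteristic $0$ and $(\ga,w)$ is separated. Then the classes of the simple $\sH(\ga,w)$-modules, suitably graded, form the basis dual to the canonical basis. That is, they can be labelled $L_\be$ so that
\[
[\al]=\sum_\be\check d_{\al\be}(q)[L_\be]
\]
for every $h$-strict partition $\al$ in the block.
\end{thm}

\begin{proof}
By Theorem~\ref{main}, the classes $[\al]$ for $\al\in\calt=\calt(\ga,w)$ form a basis of the Grothendieck group. So in operations (1) and (2) of Proposition~\ref{easy}, the whole block is killed by $E_i$ or by $F_i$. The divided power in Lemma~\ref{scopes} then matches up both the simple modules and the canonical bases. So we may assume that $a_i\gs w$ for all $i$.

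Let $\psi\al$ be the partition obtained from the $l$-display of $\al\fl$ by deleting runners $n+1,\dots,2n$, leaving $n+1$ runners. Consider the following three sets of vectors indexed by $\al\in\calt$, discarding zero vectors:
\begin{itemize}
\item
the vectors $((G,\al))$, for $G$ in the canonical basis of $\check\calv$;
\item
the vectors $((G,\psi\al))$, for $G$ in the canonical basis in type $A^{(1)}_n$;
\item
the vectors $((G,\al\fl))$, for $G$ in the canonical basis of $\calv$.
\end{itemize}
The first two sets coincide by \cite[Theorem 7.4]{fay}, since the map in that theorem sends the coefficient of a typical partition $\al$ to the coefficient of $\psi\al$.

To compare the last two, let $d^e_{\la\mu}(v)$ be the polynomials of \cite{llt} for $e$ runners. By \cite[Theorem 7.2]{llt}, the canonical basis vectors in our convention are $\sum_\la q^{2w}d^e_{\la\mu}(q^{-2})\la$ for $\mu$ $e$-regular. Such a vector involves a partition with at most $l$ parts if and only if $\mu$ has at most $l$ parts. In our two blocks these $\mu$ are the partitions $\psi\al$ and $\al\fl$, all of which are regular. The theorem of James and Mathas \cite{jm} says that $d^e_{\la\mu}(v)$ is unchanged by inserting a runner with no positive beads. So the last two sets coincide.

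By the graded form of Ariki's theorem \cite{bkdec}, the simple $H(\ga\fl,w)$-modules are dual to the canonical basis of $\calv$. Apply $\Phi$ to those in $\cald(\ga,w)$, and take the basis of $\check\calv(\ga,w)$ dual to the resulting simple modules. By (C1), the coefficients of typical partitions in this basis give the third set above. A vector in $\check\calv(\ga,w)$ is determined by these coefficients, so this basis is the canonical basis.
\end{proof}

\section{Decomposition numbers for symmetric groups and their double covers}

We now assume that $\bbf$ has characteristic $h$, and translate our results to a double cover $\hat\sss_N$ of $\sss_N$. We refer to \cite{kbook} for background. For a strict partition $\al$ of $N$, let $\mathbf S^\al$ be a modular reduction of the corresponding irreducible spin supermodule. It lies in the superblock labelled by the block of $\al$.

Let $z(\al)$ be the number of positive parts of $\al$ divisible by $h$, and let $\epsilon(\al)\in\{0,1\}$ be the parity of $N-l(\al)$. Brundan and Kleshchev \cite{bkreg} show that $\mathbf S^\al$ has a composition factor with multiplicity exactly
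\[
m(\al)=2^{\lfloor(z(\al)+\epsilon(\al))/2\rfloor}.
\]
As in \cite{fay}, the \emph{divided decomposition numbers} are $D_{\al\mathbf E}=[\mathbf S^\al:\mathbf E]/m(\al)$, for irreducible supermodules $\mathbf E$.

By \cite{kkt} (see also \cite{kl}), the irreducible supermodules $\mathbf E$ in the superblock $(\ga,w)$ correspond to the ungraded simple $\sH(\ga,w)$-modules $L_{\mathbf E}$. Under this correspondence the formal characters agree, up to a scalar depending only on the block.

\begin{lemma}\label{link}
Suppose $\calt(\ga,w)$ is non-empty. Then at $q=1$ we have $[\al]=\sum_{\mathbf E}D_{\al\mathbf E}[L_{\mathbf E}]$ for every strict partition $\al$ in the block.
\end{lemma}

\begin{proof}
By the branching rule, the formal character of $\mathbf S^\al$ is $2^{(N-l(\al)+\epsilon(\al))/2}$ times the sum of the bar-residue sequences of the standard shifted $\al$-tableaux. The number of $0$-nodes of $\al$ is $l(\al)+2b(\al)+z(\al)$, and depends only on the block. Comparing with (F3), we find that the stated equation holds up to a scalar depending only on the block.

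Take $\al$ maximal in $\calt(\ga,w)$ in the dominance order. Then $S^{\al\fl}$ is simple, so by Theorem~\ref{main} $[\al]$ is the class of a simple module. Hence $\mathbf S^\al$ has only one composition factor up to isomorphism, which must have multiplicity $m(\al)$. So the scalar is $1$.
\end{proof}

For $\mu\in\calt(\ga,w)$, let $\mathbf E^\mu$ be the irreducible supermodule corresponding to $\Phi D^{\mu\fl}$. Since $m(\al)=1$ for typical $\al$, Theorem~\ref{main} and Lemma~\ref{link} give the following.

\begin{thm}\label{typrows}
The supermodules $\mathbf E^\mu$ for $\mu\in\calt(\ga,w)$ are pairwise non-isomorphic, and they are all the irreducible supermodules in the superblock if and only if it is separated. If $\al\in\calt(\ga,w)$, then every composition factor of $\mathbf S^\al$ is some $\mathbf E^\mu$, and
\[
[\mathbf S^\al:\mathbf E^\mu]=[S^{\al\fl}:D^{\mu\fl}].
\]
\end{thm}

Next we allow parts divisible by $h$. Say that a typical partition is \emph{$d$-full} if, for each $1\ls i\ls n$, its parts include the $d$ smallest positive integers congruent to $i$ or the $d$ smallest congruent to $-i$. If we add $kh$ to one part of a $d$-full partition and the parts remain distinct, the result is $(d-k)$-full.

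In a separated block, every strict partition has the form $\al\sqcup h\pi$ with $\pi$ strict and $\al$ typical and $|\pi|$-full. Indeed, a partition with parts congruent to both $i$ and $-i$ has bar-weight greater than $|a_i|$; and $\al$ is obtained from the $w$-full partition $\ga$ by $w-|\pi|$ bead moves.

Write $P_\pi$ for the Schur $P$-function, and $p_r$ for the $r$th power sum.

\begin{thm}\label{seprows}
Suppose $\pi$ is strict, $\al$ is typical and $|\pi|$-full, and $\al\sqcup h\pi$ lies in the block $(\ga,w)$. Define integers $c_\la$ by
\[
s_{\al\fl}(x_1,\dots,x_l)\,P_\pi(x_1^h,\dots,x_l^h)=\sum_{l(\la)\ls l}c_\la\,s_\la(x_1,\dots,x_l).
\]
Then every composition factor of $\mathbf S^{\al\sqcup h\pi}$ is some $\mathbf E^\mu$, and
\[
[\mathbf S^{\al\sqcup h\pi}:\mathbf E^\mu]=(-1)^{(n+1)|\pi|}\,m(\al\sqcup h\pi)\sum_\la c_\la\,[S^\la:D^{\mu\fl}].
\]
If $(\ga,w)$ is separated, this gives every entry of its decomposition matrix.
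\end{thm}

\begin{proof}
Morris's rule \cite[III.8, Example 11]{macd} expands $p_rP_\xi$, for $r$ odd, as a sum of terms of two kinds. We may replace a part $x\gs0$ with $y=x+r$, with coefficient $(-1)^t$. Or we may insert two positive parts $x<y$ with $x+y=r$, with coefficient $2(-1)^{x+t}$. In each case the new partition must be strict, and $t$ is the number of parts of $\xi$ strictly between $x$ and $y$.

For $\be$ typical with bar-core $\ga$ and $\rho$ strict, define
\[
\iota(s_{\be\fl}\otimes P_\rho)=(-1)^{|\{(r,s)\,\mid\,0<\be_r<h\rho_s\}|}P_{\be\sqcup h\rho},
\]
taking Schur functions in $l$ variables, and extend linearly. Suppose $k$ is odd and $\be$ is $k$-full. Then two parts summing to $kh$ can be inserted in $\be\sqcup h\rho$ only if they are divisible by $h$. So Morris's rule and the Murnaghan--Nakayama rule give
\[
p_{kh}\,\iota(s_{\be\fl}\otimes P_\rho)=\iota(p_{kh}s_{\be\fl}\otimes P_\rho)+\iota(s_{\be\fl}\otimes p_kP_\rho).
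\]
Work modulo the ideal generated by the $p_{kh}$. Expand $P_\pi$ in odd power sums, and use this equation to move the power sums across the tensor product one at a time. This is permitted because $\al$ is $|\pi|$-full and multiplying by $p_{kh}$ reduces fullness by at most $k$. Each factor contributes a minus sign, and the number of factors is congruent to $|\pi|$ modulo $2$. Also, $\al$ has exactly $n\pi_s$ positive parts smaller than $h\pi_s$. Hence
\[
P_{\al\sqcup h\pi}\equiv(-1)^{(n+1)|\pi|}\sum_{\be\in\calt(\ga,w)}c_{\be\fl}P_\be.
\]

By Schur's character formula, the Brauer character of $\mathbf S^\xi$ divided by $m(\xi)$ is the image of $2^{(l(\xi)-z(\xi))/2}P_\xi$ under a linear map depending only on the block. This map kills the ideal generated by the $p_{kh}$, because the corresponding classes are $h$-singular. Every partition $\xi$ in the last congruence has $l(\xi)-z(\xi)=l$. So the same relation holds between the rows of divided decomposition numbers, and the result follows from Theorem~\ref{typrows}.
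\end{proof}

\begin{eg}
Take $h=5$, $\ga=(2,1)$ and $w=1$. The typical partitions are $(7,1)$ and $(6,2)$, which correspond to $(5)$ and $(4,1)$. So $\mathbf S^{(7,1)}=\mathbf E^{(7,1)}$ has dimension $48$, and $\mathbf S^{(6,2)}$, of dimension $112$, has factors $\mathbf E^{(7,1)}$ and $\mathbf E^{(6,2)}$. In two variables $p_5=s_{(5)}-s_{(4,1)}$, so Theorem~\ref{seprows} gives $[\mathbf S^{(5,2,1)}]=2[\mathbf E^{(6,2)}]$. This agrees with the dimension $128$ of the supermodule $\mathbf S^{(5,2,1)}$.
\end{eg}

Finally we return to the Leclerc--Thibon conjecture. Recall that James's adjustment matrix for the block $(\ga\fl,w)$ is the unitriangular matrix by which we multiply the decomposition matrix of the Hecke algebra in characteristic $0$ to obtain that of the symmetric group. Let $J$ be its submatrix with rows and columns labelled by partitions with at most $l$ parts.

\begin{cory}\label{adjust}
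Suppose $(\ga,w)$ is separated. Let $D$ be its matrix of divided decomposition numbers, and let $D^0=(\check d_{\al\be}(1))$, with rows indexed by strict partitions. Label the columns of both matrices by $\calt(\ga,w)$, using Theorems~\ref{main} and~\ref{ariki}. Then
\[
D=D^0J.
\]
In particular, the canonical basis gives the divided decomposition numbers if and only if $J$ is the identity matrix. This is the case whenever $w\ls4$ and $w<h$.
\end{cory}

\begin{proof}
By Lemma~\ref{link}, the columns of $D$ and of $D^0$ come from two bases of $\check\calv(\ga,w)$ specialised at $q=1$. So $D=D^0J'$ for some square matrix $J'$. Now restrict to the typical rows. By Theorem~\ref{main}, applied in characteristics $h$ and $0$, the matrices $D$ and $D^0$ become the linear decomposition matrices for partitions with at most $l$ parts. These are invertible and are related by $J$, so $J'=J$. The last statement follows from the cases of James's conjecture proved in \cite{ric,fw3,fw4}.
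\end{proof}

\begin{eg}
Take $h=5$, $\ga=(17,16,12,11,7,6,2,1)$ and $w=4$. This superblock of $\hat\sss_{92}$ has $a=(4,4)$, so it is separated but not RoCK. Its decomposition matrix is determined by that of the block of $\sss_{56}$ with core $(9^2,6^2,3^2)$, and is given by the canonical basis.
\end{eg}

\begin{thebibliography}{HLLY}

\bibitem[Ar]{ari}
S.~Ariki, On the decomposition numbers of the Hecke algebra of $G(m,1,n)$, \emph{J. Math. Kyoto Univ.} \textbf{36} (1996).

\bibitem[BE]{be}
J.~Brundan \& A.~Ellis, Super Kac--Moody $2$-categories, \emph{Proc. London Math. Soc.} \textbf{115} (2017).

\bibitem[BK1]{bkreg}
J.~Brundan \& A.~Kleshchev, James' regularization theorem for double covers of symmetric groups, \emph{J. Algebra} \textbf{306} (2006).

\bibitem[BK2]{bkiso}
J.~Brundan \& A.~Kleshchev, Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras, \emph{Invent. Math.} \textbf{178} (2009).

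\bibitem[BK3]{bkdec}
J.~Brundan \& A.~Kleshchev, Graded decomposition numbers for cyclotomic Hecke algebras, \emph{Adv. Math.} \textbf{222} (2009).

\bibitem[BKW]{bkw}
J.~Brundan, A.~Kleshchev \& W.~Wang, Graded Specht modules, \emph{J. Reine Angew. Math.} \textbf{655} (2011).

\bibitem[CM]{cm}
J.~Chuang \& H.~Miyachi, Runner removal Morita equivalences, in \emph{Representation theory of algebraic groups and quantum groups}, Progr. Math. \textbf{284}, 2010.

\bibitem[CR1]{cr}
J.~Chuang \& R.~Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, \emph{Ann. of Math.} \textbf{167} (2008).

\bibitem[CR2]{crp}
J.~Chuang \& R.~Rouquier, Perverse equivalences, preprint, 2017.

\bibitem[CT]{ct}
J.~Chuang \& K.~M.~Tan, Some canonical basis vectors in the basic $U_q(\widehat{\mathfrak{sl}}_n)$-module, \emph{J. Algebra} \textbf{248} (2002).

\bibitem[EK]{ek}
A.~Evseev \& A.~Kleshchev, Blocks of symmetric groups, semicuspidal KLR algebras and zigzag Schur--Weyl duality, \emph{Ann. of Math.} \textbf{188} (2018).

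\bibitem[F1]{fw4}
M.~Fayers, James's Conjecture holds for weight four blocks of Iwahori--Hecke algebras, \emph{J. Algebra} \textbf{317} (2007).

\bibitem[F2]{fw3}
M.~Fayers, Decomposition numbers for weight three blocks of symmetric groups and Iwahori--Hecke algebras, \emph{Trans. Amer. Math. Soc.} \textbf{360} (2008).

\bibitem[F3]{fay}
M.~Fayers, Comparing Fock spaces in types $A^{(1)}$ and $A^{(2)}$, arXiv:2207.01879.

\bibitem[FKM]{fkm}
M.~Fayers, A.~Kleshchev \& L.~Morotti, Decomposition numbers for abelian defect RoCK blocks of double covers of symmetric groups, arXiv:2303.03304.

\bibitem[FM]{fm}
A.~Frisk \& V.~Mazorchuk, Regular strongly typical blocks of $\mathcal O^{\mathfrak q}$, \emph{Comm. Math. Phys.} \textbf{291} (2009).

\bibitem[HLLY]{hlly}
I.~Halacheva, A.~Licata, I.~Losev \& O.~Yacobi, Categorical braid group actions and cactus groups, arXiv:2101.05931.

\bibitem[JM]{jm}
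G.~James \& A.~Mathas, Equating decomposition numbers for different primes, \emph{J. Algebra} \textbf{258} (2002).

\bibitem[KKO]{kko}
S.-J.~Kang, M.~Kashiwara \& S.~Oh, Supercategorification of quantum Kac--Moody algebras, \emph{Adv. Math.} \textbf{242} (2013).

\bibitem[KKT]{kkt}
S.-J.~Kang, M.~Kashiwara \& S.~Tsuchioka, Quiver Hecke superalgebras, \emph{J. Reine Angew. Math.} \textbf{711} (2016).

\bibitem[Ka]{kas}
M.~Kashiwara, On crystal bases of the $q$-analogue of universal enveloping algebras, \emph{Duke Math. J.} \textbf{63} (1991).

\bibitem[K1]{kbook}
A.~Kleshchev, \emph{Linear and projective representations of symmetric groups}, Cambridge University Press, 2005.

\bibitem[K2]{kle}
A.~Kleshchev, RoCK blocks of double covers of symmetric groups and generalized Schur algebras, arXiv:2411.03653.

\bibitem[KL]{kl}
A.~Kleshchev \& M.~Livesey, RoCK blocks for double covers of symmetric groups and quiver Hecke superalgebras, arXiv:2201.06870.

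\bibitem[KM]{km}
A.~Kleshchev \& R.~Muth, Generalized Schur algebras, \emph{Algebra Number Theory} \textbf{14} (2020).

\bibitem[LLT]{llt}
A.~Lascoux, B.~Leclerc \& J.-Y.~Thibon, Hecke algebras at roots of unity and crystal bases of quantum affine algebras, \emph{Comm. Math. Phys.} \textbf{181} (1996).

\bibitem[LM]{lm}
B.~Leclerc \& H.~Miyachi, Some closed formulas for canonical bases of Fock spaces, \emph{Represent. Theory} \textbf{6} (2002).

\bibitem[LT]{lt}
B.~Leclerc \& J.-Y.~Thibon, $q$-deformed Fock spaces and modular representations of spin symmetric groups, \emph{J. Phys. A} \textbf{30} (1997).

\bibitem[Ma]{macd}
I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.

\bibitem[Ri]{ric}
M.~Richards, Some decomposition numbers for Hecke algebras of general linear groups, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{119} (1996).

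\bibitem[Ro]{rou}
R.~Rouquier, $2$-Kac--Moody algebras, arXiv:0812.5023.

\end{thebibliography}

\end{document}
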